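\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Dn}{\mathbb{D}^{n+1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tf}{\tilde f}
\newcommand{\PH}{(\mathcal{H})}
\newcommand{\PP}{(\mathcal{P})}
\newcommand{\Pu}{(\mathcal{P}_{\mathrm{u}})}
\newcommand{\Pst}{(\mathcal{P}_{\mathrm{st}})}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{nntheo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A homotopy criterion for extending a Morse germ\\ from the sphere to the ball}
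\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask when a Morse germ along $\Sn$ extends to the ball without critical points. Seigneur gave a necessary condition on the integral Morse complex and showed that it is not sufficient.

We strengthen it to a condition of homotopy theory. For $n\geq5$, the new condition is necessary and sufficient whenever the global extrema are the only critical points of index $0$, $1$, $n-1$ or $n$. For $n\geq 7$ we find exactly which bounds on the indices make it sufficient. Adding surgery obstructions gives a criterion for all germs when $n\geq5$. We also prove that Seigneur's condition, with $\Z$ replaced by the sphere spectrum, is sufficient in an optimal range of indices.
\end{abstract}

\section{Introduction}

Suppose that a function without critical points is given near the boundary of $\Dn$. When is it the germ of a function without critical points on the whole ball? This article gives a necessary and sufficient condition for $n\geq5$.

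We follow the conventions of \cite{Se}. A \emph{Morse germ} $\tf$ is the germ along $\Sn$ of a function without critical points, whose restriction $f$ to $\Sn$ is a Morse function with distinct critical values. A critical point of $f$ has label $-$ if $\tf$ increases there towards the interior of the ball, and label $+$ otherwise. We always assume that the global minimum has label $-$ and the global maximum has label $+$, since otherwise every extension has an interior extremum.

The question belongs to Arnold's Problem 1981-8 \cite{Ar}. It was solved by Blank and Laudenbach \cite{BL} for $n=1$ and by Curley \cite{Cu} for $n=2$. In higher dimensions, Barannikov \cite{Ba} obtained obstructions from the Morse complex over a field. Seigneur \cite{Se} obtained a necessary condition $\PP$ on the Morse complex over $\Z$, recalled in Section \ref{nec}. For $n\geq6$ and intermediate indices between $2$ and $n-2$, he showed that $\PP$ is sufficient when the critical values are ordered by index, and when only two consecutive indices occur. He also showed that it is not sufficient in general. Further obstructions are due to Pushkar \cite{Pu} and Iwakura \cite{Iw}.

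We say that $\tf$ is \emph{of type $(a,b)$}, for integers $a,b\geq0$, if apart from the two global extrema:
\begin{itemize}
\item every point of label $-$ has index at least $a$;
\item every point of label $+$ has index at most $n-b$.
\end{itemize}
Nothing is assumed about the order of the critical values.

A non-critical extension cuts the ball into slices, one for each critical point of $f$. Each slice is a product cobordism between two faces, which depend on the label. Our property $\PH$ asks only for a contractible finite complex that contains $\Sn$ and is cut in the same way, each slice being homotopy equivalent to both of its faces (Definition \ref{filling}). It involves no manifold structure and no Poincar\'e duality.

\begin{nntheo}[Theorem \ref{main} and Proposition \ref{sharp}, Section \ref{suff}]
Let $n\geq5$ and assume that
\begin{equation}\label{range}
\min(a,b)\geq2,\quad\text{or}\quad\max(a,b)\geq3,\quad\text{or}\quad n\text{ is odd and }\max(a,b)\geq2 .
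\end{equation}
Then a germ of type $(a,b)$ extends non-critically if and only if it has property $\PH$. If $n\geq7$ and \eqref{range} fails, some germ of type $(a,b)$ has property $\PH$ and does not extend non-critically.
\end{nntheo}

The counterexamples are detected by a Whitehead torsion when $n$ is odd and by a twisted signature when $n$ is even. Once torsions and surgery obstructions are taken into account, no hypothesis on the indices is needed.

\begin{nntheo}[Theorem \ref{all}, Section \ref{suff}]
Let $n\geq5$. An arbitrary Morse germ extends non-critically if and only if it has a simple contractible filling $B$ whose two surgery obstructions $\sigma(B)$ and $\theta(B)$ vanish.
\end{nntheo}

In a large range, $\PH$ can be replaced by a condition of the same form as Seigneur's. We observe that $\PP$ makes sense with chain complexes replaced by spectra or by spaces. This gives a stable property $\Pst$ and an unstable property $\Pu$. They depend only on the attaching maps of the cells of $f$, on their order and on their labels. We have
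\[
\text{non-critical extension}\ \Longrightarrow\ \PH\ \Longrightarrow\ \Pu\ \Longrightarrow\ \Pst\ \Longrightarrow\ \PP .
\]

\begin{nntheo}[Theorem \ref{stable} and Proposition \ref{whitehead}, Section \ref{stablesec}]
Let $n\geq5$ and $a,b\geq2$. For a germ of type $(a,b)$, the existence of a non-critical extension is equivalent to:
\begin{itemize}
\item $\Pu$, if $a+2b>n$;
\item $\Pst$, if $a+b+\min(a,b)>n$;
\item $\PP$, if $a+b\geq n-1$.
\end{itemize}
If $a+b+\min(a,b)\leq n$, some germ of type $(a,b)$ has property $\Pst$ and does not extend non-critically.
\end{nntheo}

For instance, $\Pst$ settles the question when all intermediate indices lie strictly between $n/3$ and $2n/3$. The last item contains the case of two consecutive indices in $[2,n-2]$. We do not treat $n=3,4$, and for $n=5,6$ we do not know whether \eqref{range} is optimal.

The article is organized as follows.

\textbf{Section \ref{prel}} restates the problem in terms of slicings and quotes two theorems of differential topology.

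\textbf{Section \ref{nec}} defines the three new properties and proves that they are necessary.

\textbf{Section \ref{suff}} builds extensions from homotopical data and gives the counterexamples outside the range \eqref{range}.

\textbf{Section \ref{stablesec}} deals with the sufficiency of $\Pu$, $\Pst$ and $\PP$.

The necessity statements come from classical Morse theory on manifolds with boundary; see \cite{BNR}, and \cite{Pu} for the associated filtered cell complexes. For sufficiency we use surgery \cite{Wa} and the disjunction theorem of Hatcher and Quinn \cite{HQ}, instead of paths of functions. The idea of controlling a manifold only up to the middle dimension is Kreck's \cite{Kr}. The idea of desuspending a Spanier--Whitehead dual comes from embedding theory \cite{CW}, and our signature argument follows Casson and Gordon \cite{CG}. The sphere spectrum plays a similar role in the classification of generating functions by Courte and Shende \cite{CS}.

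\section{Preliminaries}\label{prel}

\subsection{Notation}

\begin{itemize}
\item From now on $n\geq5$, and $k=\lfloor n/2\rfloor$.
\item The critical points of $f$ are $x_1,\dots,x_m$. We choose $t_0<f(x_1)<t_1<\dots<f(x_m)<t_m$ and put
\[
L_i=f^{-1}(t_i),\quad T_i=f^{-1}[t_{i-1},t_i],\quad X_i=\{f\leq t_i\},\quad Y_i=\{f\geq t_i\}.
\]
The spaces $X_1,\dots,X_m$ are based at $x_1$, and $Y_0,\dots,Y_{m-1}$ are based at $x_m$. The manifolds $X_1=T_1$, $Y_1$, $X_{m-1}$ and $Y_{m-1}$ are balls.
\item A map is \emph{$s$-connected} if, for all base points, it is bijective on $\pi_j$ for $j<s$ and onto on $\pi_s$. Relative homotopy groups of a map are those of its mapping cylinder.
\item A \emph{cobordism} $Z$ is a compact manifold whose boundary is the union of two faces $\partial_0Z$ and $\partial_1Z$ along their common boundary. It is a \emph{product} if it is $\partial_0Z\times[0,1]$ with the side collapsed. Handles are attached on $\partial_0Z$.
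\item Passing from $\tf$ to $-\tf$ exchanges the labels, and turns type $(a,b)$ into type $(b,a)$.
\item Any choice of labels for a Morse function is realized by a germ \cite[Lemma 4.1]{Se}.
\end{itemize}

\subsection{Slicings}

\begin{definition}
Let $B$ be a finite CW complex containing $\Sn$ as a subcomplex. A \emph{slicing} of $B$ is a decomposition into subcomplexes $B=C_1\cup\dots\cup C_m$ such that $C_i\cap\Sn=T_i$, and $C_i\cap C_j=\emptyset$ for $|i-j|>1$. Its \emph{levels} are $B_i=C_i\cap C_{i+1}$, together with $B_0=B_m=\emptyset$. The \emph{faces} of $C_i$ are
\[
(\partial_0C_i,\partial_1C_i)=
\begin{cases}
(B_{i-1}\cup T_i,\ B_i)&\text{if $x_i$ has label $-$,}\\
(B_{i-1},\ T_i\cup B_i)&\text{if $x_i$ has label $+$.}
\end{cases}
\]
For a compact manifold $W$ with boundary $\Sn$, we write $W_i$ for the slices and $V_i$ for the levels. We then require $V_i$ to be a neat smooth hypersurface with boundary $L_i$, so that $W_i$ is a cobordism between its faces.
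\end{definition}

\begin{lemma}\label{geom}
The germ $\tf$ extends non-critically if and only if some compact contractible manifold $W$ with boundary $\Sn$ has a slicing into product cobordisms. If $F$ is a non-critical extension, one can take $W_i=F^{-1}[t_{i-1},t_i]$.
\end{lemma}

\begin{proof}
Let $F$ be a non-critical extension and let $x_i$ have label $-$. A partition of unity gives a vector field $\xi$ on $W_i$ that satisfies $dF(\xi)=1$ and points strictly into the ball along $T_i$. Every orbit enters through $V_{i-1}\cup T_i$ and leaves through $V_i$, so $W_i$ is a product. For the label $+$, use $-F$.

Conversely, let $W$ be given. The product structures give diffeomorphisms $\psi_i:\partial_0W_i\to\partial_1W_i$ relative to the boundary. According to whether $x_i$ has label $-$ or $+$, put
\begin{align*}
W_i^*&=V_{i-1}\times[t_{i-1},t_i]\ \cup\ \{(x,t): x\in T_i,\ f(x)\leq t\leq t_i\},\\
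\text{or}\quad W_i^*&=V_i\times[t_{i-1},t_i]\ \cup\ \{(x,t): x\in T_i,\ t_{i-1}\leq t\leq f(x)\}.
\end{align*}
Using $\psi_i$, the bottom and the top of $W_i^*$ are identified with $V_{i-1}$ and $V_i$. These pieces glue to a smooth manifold $W^*$ homeomorphic to $W$. Its boundary is the graph of $f$, which we identify with $\Sn$. The coordinate $t$ is a non-critical function $F^*$ that extends $f$ with the same labels as $\tf$.

The closed manifold $W^*\cup_{\Sn}\Dn$ is a homotopy sphere. Composing $\psi_1$ with a diffeomorphism supported in a small disk changes it by connected sum with the corresponding twisted sphere. Since $n+1\geq6$, every homotopy sphere arises in this way, so we can make $W^*\cup\Dn$ standard. The disk theorem then identifies $W^*$ with $\Dn$, by a diffeomorphism that is the identity on $\Sn$.

It remains to correct the germ. Let $s$ be a collar coordinate. Choose a function $\beta(s)\in[0,1]$ equal to $1$ near $0$, supported in $[0,\varepsilon]$, with $|s\beta'(s)|\leq\varepsilon$. Put $F=F^*+\beta(s)(\tf-F^*)$. Then
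\[
dF=(1-\beta)\,dF^*+\beta\,d\tf+O(\varepsilon).
\]
Along $\Sn$, no convex combination of $dF^*$ and $d\tf$ vanishes, because the restrictions and the labels agree. Hence $F$ is non-critical for small $\varepsilon$.
\end{proof}

\subsection{Handle trading and disjunction}

\begin{theorem}[Handle trading, \cite{WaG}]\label{trade}
Let $Z$ be a cobordism of dimension $d\geq6$, with a handle decomposition that has no handle of index less than $s$. If $s\leq d-4$ and $(Z,\partial_0Z)$ is $s$-connected, the $s$-handles can be removed at the cost of adding only $(s+2)$-handles.
\end{theorem}

\begin{theorem}[Disjunction, {\cite{HQ}, \cite[Theorem E]{GK}}]\label{disj}
Let $N$ be a compact $n$-manifold, $Q\subset N$ a compact neat submanifold of codimension $j$, and $S$ a closed manifold of dimension $s$. The square formed by the spaces of embeddings and the spaces of maps of $S$ into $N\setminus Q$ and into $N$ is $(n-2s+j-3)$-cartesian.
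\end{theorem}

We use only the following consequence. Suppose that $n+j\geq2s+3$, and consider homotopies that start at a given embedding $S\to N$ and end at a map avoiding $Q$. Then every such homotopy can be deformed, among such homotopies, into an isotopy.

\section{Necessary homotopical conditions}\label{nec}

\subsection{Fillings and reductions}

\begin{definition}\label{filling}
A sliced complex $B$ is an \emph{$s$-filling} of $\tf$ if all the inclusions $\partial_0C_i\subset C_i$ and $\partial_1C_i\subset C_i$ are $s$-connected. It is a \emph{filling} if they are homotopy equivalences. The germ has \emph{property $\PH$} if it has a contractible filling.
\end{definition}

These notions are the same for $\tf$ and $-\tf$.

The next definition can be read in pointed spaces, in spectra, or in chain complexes of abelian groups. In the last two cases, $X_i$ stands for its suspension spectrum or its reduced chain complex. Diagrams commute up to specified homotopies.

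\begin{definition}
A \emph{reduction} of $\tf$ is a sequence $K_1\to\dots\to K_m$ with a map of sequences $r:X\to K$, such that $K_1$ and $K_m$ are contractible and, for $i\geq2$:
\begin{itemize}
\item if $x_i$ has label $+$, the map $K_{i-1}\to K_i$ is an equivalence;
\item if $x_i$ has label $-$, the square formed by $X_{i-1}$, $X_i$, $K_{i-1}$, $K_i$ is a homotopy pushout.
\end{itemize}
The germ has \emph{property $\Pu$} if it has a reduction in spaces, and \emph{property $\Pst$} if it has a reduction in spectra.
\end{definition}

Concretely, one starts from a point and goes up through the cells of $f$. A cell of label $-$ is added to $K$, along the image of its attaching map. For a cell of label $+$, the image of the attaching map must be null-homotopic in $K$, and one chooses a null-homotopy. The final complex must be contractible.

In particular, for a reduction in spaces we may take the $K_i$ to be subcomplexes of a finite complex $K_m$, with one cell for each point of label $-$. If $\tf$ is of type $(a,b)$, every $K_i$ is $(a-1)$-connected.

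\subsection{Comparison with Seigneur's condition}

Write the Morse complex of $f$ as $\Z\cC=\Z\cC^+\oplus\Z\cC^-$, according to the labels, and let $\partial$ be its differential. Seigneur's group $G(\tf)$ consists of the graded automorphisms
\[
M=\begin{pmatrix}I&0\\N&I\end{pmatrix},
\]
where $N$ sends each point of label $+$ to a combination of lower points of label $-$. Property $\PP$ says that, for some such $M$, the module $\Z\cC^+$ is a subcomplex for $M\partial M^{-1}$, with homology $\Z$ in degree $n$ and zero elsewhere. Equivalently, the kernel of
\[
\rho=(N\ \ I):\Z\cC\to\Z\cC^-
\]
is a subcomplex of $(\Z\cC,\partial)$ with this homology.

\begin{lemma}\label{chains}
Property $\PP$ holds if and only if $\tf$ has a reduction in chain complexes.
\end{lemma}

\begin{proof}
Filtered by the critical values, $\Z\cC$ is a model for the sequence of chain complexes of the $X_i$. The augmentation splits it as the sum of $\Z x_1$ and the reduced complex.

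Let $r:X\to K$ be a reduction. The successive quotients of $K$ vanish at the points of label $+$, and are those of $X$ at the points of label $-$. So we may replace $\Z x_1\oplus K$ by a filtered free complex with basis $\cC^-$, and $\mathrm{id}\oplus r$ by a filtered chain map $\rho$ defined on $\Z\cC$. The restriction of $\rho$ to the submodule $\Z\cC^-$ is triangular, with diagonal entries $\pm1$. After a triangular change of basis in the target, $\rho=(N\ \ I)$ with $N$ as above. The target has the homology of a point and $\rho$ is bijective on $H_0$. Hence $\ker\rho$ has the required homology.

Conversely, assume $\PP$. The homology of $\Z\cC/\ker\rho$ is $\Z x_1$ in degree $0$ and vanishes in degrees $1$ to $n-1$. In degree $n$ it is both finite and free, so it vanishes there too. Dividing the source and the target of $\rho$ by $\Z x_1$ gives a reduction.
\end{proof}

\begin{theorem}\label{necessary}
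If $\tf$ extends non-critically, it has property $\PH$. Moreover $\PH\Rightarrow\Pu\Rightarrow\Pst\Rightarrow\PP$.
\end{theorem}

\begin{proof}
The first assertion follows from Lemma \ref{geom}. Given a contractible filling, put $K_i=C_1\cup\dots\cup C_i$ and let $r$ be the inclusion. Since $C_i$ deformation retracts onto $\partial_0C_i$, this is a reduction in spaces. Passing to suspension spectra, and then to chains, preserves homotopy pushouts. We conclude by Lemma \ref{chains}.
\end{proof}

\subsection{Duality}

Consider sequences of finite spectra $P_1\to\dots\to P_m$ and $Q_0\leftarrow\dots\leftarrow Q_{m-1}$, with $P_1$ and $Q_{m-1}$ contractible. Let $P\boxtimes Q$ be the homotopy colimit of
\begin{equation}\label{zigzag}
P_1\wedge Q_0\leftarrow P_1\wedge Q_1\to P_2\wedge Q_1\leftarrow\dots\leftarrow P_{m-1}\wedge Q_{m-1}\to P_m\wedge Q_{m-1}.
\end{equation}
The sphere $\Sn$ is the homotopy colimit of $T_1\leftarrow L_1\to T_2\leftarrow\dots\to T_m$. So the diagonal maps $T_i\to X_i\wedge Y_{i-1}$ and $L_i\to X_i\wedge Y_i$ define a stable class $\Delta\in\pi_n(X\boxtimes Y)$.

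\begin{lemma}\label{duality}
For every reduction $r:X\to K$ of $\tf$ in spectra, there is a reduction $r':Y\to K'$ of $-\tf$ in spectra such that $(r\boxtimes r')_*\Delta=0$.
\end{lemma}

\begin{proof}
Let $D$ denote the Spanier--Whitehead dual. The two end terms of \eqref{zigzag} are contractible, so $\Sigma^{-1}(P\boxtimes Q)$ is the fibre of the difference map
\[
\bigoplus_{i=1}^{m-1}P_i\wedge Q_i\longrightarrow\bigoplus_{i=2}^{m-1}P_i\wedge Q_{i-1}.
\]
Now $P_i\wedge Q_j$ is the spectrum of maps $DQ_j\to P_i$. The fibre is therefore the spectrum of maps of sequences $DQ\to P$, with indices from $1$ to $m-1$. This gives a natural isomorphism
\[
\pi_n(P\boxtimes Q)\cong[\Sigma^{n-1}DQ,P].
\]
The class $\Delta$ corresponds to a map of sequences $\delta:\Sigma^{n-1}DY\to X$. Its component $\delta_i$ is adjoint to the map $\Sn\to\Sigma(X_i\wedge Y_i)$ obtained by collapsing onto a bicollar of $L_i$ and applying the diagonal. On homology, $\delta_i$ is thus, up to sign,
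\[
\tilde H^j(Y_i)\longrightarrow H^j(L_i)\xrightarrow{\ \cap[L_i]\ }H_{n-1-j}(L_i)\longrightarrow\tilde H_{n-1-j}(X_i).
\]
This is the Alexander duality isomorphism, so $\delta$ is an equivalence.

For $1\leq i\leq m-1$, let $J_i\to X_i$ be the fibre of $r$ and put $K_i'=\Sigma^{n-1}DJ_i$. Let $r':Y\to K'$ be dual to the composite of $J\to X$ with $\delta^{-1}$. The spectra $K'_1$ and $K'_{m-1}$ are contractible, and we take $K'_0$ to be a point.

If $x_i$ has label $-$ for $\tf$, then $J_{i-1}\to J_i$ is an equivalence, hence so is $K'_i\to K'_{i-1}$. If $x_i$ has label $+$, the square formed by $J_{i-1},J_i,X_{i-1},X_i$ is a homotopy pushout, hence so is its dual. Thus $r'$ is a reduction of $-\tf$. By naturality, $(r\boxtimes r')_*\Delta$ corresponds to the composite $J\to X\to K$, which is null.
\end{proof}

\section{From homotopy to geometry}\label{suff}

\subsection{A realization theorem}

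The following theorem is the main step. It needs a filling only up to the middle dimension, and we will use this freedom in Section \ref{stablesec}.

\begin{theorem}\label{realize}
Let $\tf$ be of type $(a,0)$ with $n+a\geq2k+3$; that is, $a\geq2$ if $n$ is odd and $a\geq3$ if $n$ is even. Let $B$ be a $(k+1)$-filling of $\tf$ such that:
\begin{itemize}
\item[(i)] the inclusion $\Sn\to B$ is stably null-homotopic;
\item[(ii)] some reduction $r:X\to K$ in spaces extends to a map $r:B\to K_m$ with $r(C_i)\subset K_i$ for all $i$.
\end{itemize}
Then $\tf$ extends non-critically.
\end{theorem}

We call handles of index $k$ or $k+1$ \emph{middle handles}. We will build a sliced manifold whose slices have only middle handles, move all these handles down to the first slice, and discard them there. The next lemma moves them past a point of label $-$.

\begin{lemma}\label{push}
Let $\tf$ and $B$ be as in Theorem \ref{realize}, and let $x_i$ have label $-$, with $i\geq2$. Let $V$ be a compact manifold with boundary $L_{i-1}$, and let $Z$ be a cobordism with $\partial_0Z=V\cup T_i$ that has only middle handles. Let $\Phi:Z\to C_i$ be a map that is the identity on $T_i$ and restricts to a $k$-connected map $V\to B_{i-1}$.

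Then $Z$ contains a cobordism $A$ from $V$ to some $V'$, meeting $\partial Z$ only in $V$, such that:
\begin{itemize}
\item $A$ has only middle handles;
\item the closure of $Z\setminus A$ is a product from $V'\cup T_i$ to $\partial_1Z$;
\item $\Phi|_A$ is homotopic, relative to $V$, to a map into $B_{i-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $N=V\cup T_i$ and let $j\geq a$ be the index of $x_i$. We claim that
\begin{equation}\label{onto}
\pi_h(B_{i-1},V)\longrightarrow\pi_h(C_i,N)\quad\text{is onto for }h=k,\,k+1 .
\end{equation}
Up to homotopy, $B_{i-1}$ is obtained from $V$ by attaching cells of dimension at least $k+1$, and $\partial_0C_i$ is obtained from $N$ by attaching the same cells. So $\pi_k(\partial_0C_i,N)$ vanishes, and $\pi_{k+1}(\partial_0C_i,N)$ is generated as a $\pi_1(N)$-module by the $(k+1)$-cells. Since $j\geq2$, the inclusion $V\subset N$ is bijective on $\pi_0$ and onto on $\pi_1$. Hence $\pi_h(B_{i-1},V)$ maps onto $\pi_h(\partial_0C_i,N)$. The latter maps onto $\pi_h(C_i,N)$ because $B$ is a $(k+1)$-filling. This proves \eqref{onto}.

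Suppose first that all handles of $Z$ have the same index $h$. Let $e:S\to N$ be the embedding of the union of their attaching spheres. The restriction of $\Phi$ to the cores gives null-homotopies of these spheres in $C_i$. By \eqref{onto}, there is a homotopy from $e$ to a map into $V$, along which these null-homotopies deform into null-homotopies in $B_{i-1}$.

Let $Q\subset T_i$ be the ascending disk of $x_i$. It has codimension $j$, and the gradient flow deforms $N\setminus Q$ into $V$. Since $\dim S\leq k$ and $n+j\geq2k+3$, Theorem \ref{disj} replaces our homotopy by an isotopy ending in $N\setminus Q$. We continue this isotopy by the flow until it ends in the interior of $V$. After the isotopy, the handles are attached to a collar of $V$, and the images of their cores deform into $B_{i-1}$ relative to their boundaries. We take for $A$ the union of this collar and the handles.

In general, attach the $k$-handles first and apply this argument to them. We get a cobordism $A'$ from $V$ to some $V''$, and we deform $\Phi$, relative to $N$, so that $\Phi(A')\subset B_{i-1}$. The map $A'\to B_{i-1}$ is $k$-connected, because $V\to A'$ is $(k-1)$-connected and $V\to B_{i-1}$ is $k$-connected. The inclusion $V''\subset A'$ is $(n-k)$-connected, and $n-k\geq k$. So $V''\to B_{i-1}$ is again $k$-connected, and we can repeat the argument for the $(k+1)$-handles.
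\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
\textbf{Step 1: slices with only middle handles.}
By (i) and the Pontryagin--Thom construction, there is a stably framed compact manifold $W$ with boundary $\Sn$, and a map $\Phi:W\to B$ extending the inclusion. After giving the $B_i$ bicollars, transversality provides a slicing of $W$ with $\Phi(W_i)\subset C_i$.

Let $A$ be a stably framed cobordism from $V_i$ to $V_i'$, with a map to $B_i$ extending $\Phi|_{V_i}$. We can cut $W$ along $V_i$, glue in the double $A\cup_{V_i'}(-A)$, and take $V_i'$ as the new level. This adds $A$ to $W_i$ and $-A$ to $W_{i+1}$. We call this operation \emph{inserting} $A$.

We use surgery below the middle dimension \cite[Theorem 1.2]{Wa}, which requires only that the target be a finite complex. By inserting traces of surgeries, we make every $V_i\to B_i$ $k$-connected. Then both faces of $W_i$ map to $C_i$ by $k$-connected maps. By surgery in the interior of $W_i$, we make $W_i\to C_i$ $(n-k)$-connected; note that $n-k=\lfloor(n+1)/2\rfloor$.

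It follows that the inclusions of both faces in $W_i$ are $(n-k-1)$-connected. We have $k-1\leq n-k-1\leq n-3$. Apply Theorem \ref{trade} from $\partial_0W_i$ for $s=0,\dots,k-1$, and then from $\partial_1W_i$ for $s=0,\dots,n-k-1$. The first round removes the handles of index less than $k$. The second removes those of index greater than $k+1$, and creates none of index less than $k$. So only middle handles remain.

\medskip\noindent\textbf{Step 2: moving the handles down.}
We now change the slicing, and deform $\Phi$ relative to $\Sn$. By descending induction on $i$, we arrange that:
\begin{itemize}
\item $W_j$ is a product for $j>i$, and has only middle handles for $j\leq i$;
\item $\Phi(W_j)\subset C_1\cup\dots\cup C_j$ for $j>i$, and $\Phi(W_j)\subset C_j$ for $j\leq i$;
\item $\Phi:V_j\to B_j$ is $k$-connected for $j<i$.
\end{itemize}
For $i=m$ this is Step 1. Assume it for some $i\geq2$.

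If $x_i$ has label $-$, let $A\subset W_i$ be given by Lemma \ref{push}. If $x_i$ has label $+$, then $\partial_0W_i=V_{i-1}$, and we let $A$ be $W_i$ minus a collar of $\partial_1W_i$. In this case too $\Phi|_A$ deforms into $B_{i-1}$ relative to $V_{i-1}$, because $(C_i,B_{i-1})$ is $(k+1)$-connected and $A$ has only middle handles.

In both cases, extend the deformation of $\Phi|_A$ successively over $W_i,W_{i+1},\dots$, relative to $\Sn$, with values in $C_1\cup\dots\cup C_j$ on $W_j$. Then transfer $A$ from $W_i$ to $W_{i-1}$. The three statements now hold for $i-1$.

\medskip\noindent\textbf{Step 3: discarding the first slice.}
At the end, $W_2,\dots,W_m$ are products, and $r\Phi$ maps $W_{\leq j}=W_1\cup\dots\cup W_j$ into $K_j$. For $j\geq2$, consider
\[
H_*(X_j,X_{j-1})\longrightarrow H_*(W_{\leq j},W_{\leq j-1})\longrightarrow H_*(K_j,K_{j-1}).
\]
If $x_j$ has label $-$, the first map and the composite are isomorphisms. If $x_j$ has label $+$, the last two groups vanish. So the second map is always an isomorphism, and the five lemma gives
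\[
H_*(W,W_1)\cong H_*(K_m,K_1)=0 .
\]

The manifold $U=W_2\cup\dots\cup W_m$ is an orientable cobordism from $V_1$ to the ball $Y_1$. We have just shown that $H_*(U,V_1)=0$, and Lefschetz duality gives $H_*(U,Y_1)=0$. The slice $W_1$ is simply connected because $k\geq2$. So is $V_1$, because the dual handles of $W_1$ have index at least $n-k\geq3$. So is $U$, which is obtained from $V_1$, up to homotopy, by attaching cells of dimension at least $a\geq2$.

Thus $U$ is a simply connected $h$-cobordism of dimension at least $6$. It is contractible, and $V_1$ is diffeomorphic to $Y_1$ relative to $L_1$. By the disk theorem, $Y_1$ is diffeomorphic to $T_1$ relative to $L_1$. We can therefore replace $W_1$ by a product from $T_1$ to $V_1$. The new manifold deformation retracts onto $U$ and is sliced into products. We conclude by Lemma \ref{geom}.
\end{proof}

\subsection{Arbitrary germs}

Let $B$ be a contractible filling. The generator of $H_{n+1}(B,\Sn)$ gives, by the Mayer--Vietoris boundary, classes $[B_i]\in H_n(B_i,L_i)$. We say that $B$ is \emph{simple} if:
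\begin{itemize}
\item the inclusions of the faces in the slices are simple homotopy equivalences;
\item each $(B_i,L_i)$ is a simple Poincar\'e pair \cite[Chapter 2]{Wa} with fundamental class $[B_i]$.
\end{itemize}
Each slice is then a simple Poincar\'e cobordism, since it is simply equivalent to a product. For a finite complex $Z$, we write $L^s_*(Z)$ for the sum of the Wall groups of the fundamental groups of its components.

Let $B$ be simple, and extend the inclusion of $\Sn$ to a map $\Phi:\Dn\to B$. Transversality gives a slicing of $\Dn$ and degree one normal maps $V_i\to B_i$, which are the identity on $L_i$. Their surgery obstructions form an element
\[
\sigma(B)\in\bigoplus_iL_n^s(B_i).
\]
If $\sigma(B)=0$, insert normal cobordisms to make every $V_i\to B_i$ a simple homotopy equivalence. The normal maps $W_i\to C_i$ then have surgery obstructions relative to their boundaries. Let $\theta(B)$ be the class of this family of obstructions in the cokernel of
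\[
d:\bigoplus_iL^s_{n+1}(B_i)\longrightarrow\bigoplus_iL^s_{n+1}(C_i),
\]
where $d$ is the difference of the maps induced by $B_i\subset C_i$ and $B_i\subset C_{i+1}$.

Both classes depend only on $B$. Indeed, any two maps $\Phi$ are homotopic relative to $\Sn$, so any two sets of choices are related by a sliced normal cobordism. This proves the claim for $\sigma$. For $\theta$, let $\tau_i$ be the obstruction of the normal cobordism between the two choices of $V_i$. By additivity, the two families differ by $\pm d((\tau_i)_i)$.

\begin{theorem}\label{all}
A Morse germ along $\Sn$, $n\geq5$, extends non-critically if and only if it has a simple contractible filling $B$ with $\sigma(B)=0$ and $\theta(B)=0$.
\end{theorem}

\begin{proof}
If the germ extends, take $B=\Dn$, sliced as in Lemma \ref{geom}, and $\Phi=\mathrm{id}$.

Conversely, since $\sigma(B)=0$, we may assume that each $V_i\to B_i$ is a simple homotopy equivalence. By Wall's realization theorem \cite[Theorems 5.8 and 6.5]{Wa}, every element of $L^s_{n+1}(B_i)$ is the obstruction of a normal cobordism, relative to $L_i$, from this map to another simple homotopy equivalence. Inserting such cobordisms changes the obstructions of the $W_i$ by an arbitrary element of the image of $d$. Since $\theta(B)=0$, we can make them all vanish.

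Surgery in the interiors now makes each $W_i\to C_i$ a simple homotopy equivalence. Then $W$ is homotopy equivalent to $B$, hence contractible. Each $W_i$ is an $s$-cobordism, hence a product. We conclude by Lemma \ref{geom}.
\end{proof}

\subsection{The homotopy criterion}

\begin{theorem}\label{main}
Let $n\geq5$ and let $(a,b)$ satisfy \eqref{range}. A germ of type $(a,b)$ extends non-critically if and only if it has property $\PH$.
\end{theorem}

\begin{proof}
Necessity is part of Theorem \ref{necessary}. Let $B$ be a contractible filling. It satisfies (i) and (ii) of Theorem \ref{realize}, with $K_i=C_1\cup\dots\cup C_i$, and likewise for $-\tf$. This proves the theorem when $n+\max(a,b)\geq2k+3$. The remaining case is $n$ even and $a=b=2$, for which we use Theorem \ref{all}.

Let $0<i<m$. The complexes $C_1\cup\dots\cup C_i$ and $C_{i+1}\cup\dots\cup C_m$ are simply connected, because $a=b=2$. Their union is contractible. By Mayer--Vietoris, $B_i$ is connected and $\pi_1(B_i)$ is perfect. The plus construction gives a homology equivalence $B_i\subset B_i^+$, with $B_i^+$ finite and simply connected.

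Replace each $C_i$ by $B_{i-1}^+\cup C_i\cup B_i^+$, where $B_0^+=B_m^+=\emptyset$. This changes no homology group. By van Kampen's theorem, the new slices and their union are simply connected. So are the new faces: up to homotopy, each is a ball, a new level, or a new level with one cell of dimension at least $2$ attached. We have therefore obtained a contractible filling whose non-empty levels and slices are simply connected. We call it $B$ again.

This filling is simple. There is no Whitehead torsion, so we need only check Poincar\'e duality with integer coefficients. By the five lemma, a level satisfies duality if and only if its union with an adjacent manifold $T_i$ does. The two faces of $C_i$ are homotopy equivalent relative to their common boundary, compatibly with their fundamental classes. So duality passes from $B_{i-1}$ to $B_i$, starting from $B_0=\emptyset$.

The normal maps on the two faces of $W_i$ are normally cobordant, and $\Phi$ is the identity on $T_i$. Hence the obstructions of $V_{i-1}\to B_{i-1}$ and $V_i\to B_i$ agree in $L_n^s(\mathrm{pt})$. Starting again from $B_0=\emptyset$, we get $\sigma(B)=0$. Finally $\theta(B)=0$, because $L^s_{n+1}(\mathrm{pt})=0$ for $n$ even.
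\end{proof}

\subsection{Germs with a contractible filling that do not extend}

\begin{proposition}\label{sharp}
For odd $n\geq7$ there is a germ of type $(1,1)$, and for even $n\geq8$ a germ of type $(1,2)$, that has property $\PH$ and does not extend non-critically.
\end{proposition}

These germs and their opposites cover all the pairs $(a,b)$ excluded by \eqref{range}.

Both examples have the following form. The sphere is a chain $R_1\cup R_2\cup R_3\cup R_4$ of compact connected manifolds, with $R_4$ a ball. The hypersurfaces $N_j=R_j\cap R_{j+1}$ are regular levels of $f$, in increasing order. The critical points in $R_1$, $R_2$, $R_3$, $R_4$ have labels $-$, $+$, $-$, $+$ respectively. It is enough to construct such a chain whose union is a homotopy sphere. A connected sum inside $R_3$ then makes the union standard, without changing $R_3$ up to homeomorphism relative to its boundary.

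\begin{lemma}\label{blocks}
Let $\tf$ be a germ of this form.
\begin{itemize}
\item[(i)] Let $Z\supset N_2$ be a finite complex, with homotopy equivalences $R_2\cup Z\to R_1$ relative to $N_1$ and $Z\cup R_3\to R_4$ relative to $N_3$. Suppose that $Z\to R_1$ is a homology equivalence and that the image of $\pi_1(Z)$ normally generates $\pi_1(R_1)$. Then $\tf$ has property $\PH$.
\item[(ii)] If $\tf$ extends non-critically, there is a compact manifold $V$ with boundary $N_2$, with diffeomorphisms $R_2\cup V\cong R_1$ relative to $N_1$ and $V\cup R_3\cong R_4$ relative to $N_3$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take $B_i=X_i$ if $L_i\subset R_1$, and $B_i=Y_i$ if $L_i\subset R_4$. Otherwise let $B_i$ be the union of $Z$ and the part of $\Sn$ between $L_i$ and $N_2$. The two faces associated with each $x_i$ are then homotopy equivalent relative to their common boundary. Let $C_i$ be the relative mapping cylinder of this equivalence. The union of the $C_i$ is equivalent to the homotopy pushout of $R_1\leftarrow Z\to R_4$, which is acyclic and simply connected.

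(ii) Let $V$ be the level of the extension that contains $N_2$, and compose the diffeomorphisms between faces given by Lemma \ref{geom}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp} for $n$ odd]
Let $G=\Z\times SL_2(\mathbb F_5)$. We have $H_1(G)=\Z$ and $H_2(G)=0$, and $G$ is normally generated by $(1,x)$ for any non-central $x$. By Kervaire's characterization of knot groups \cite{Ke}, $G$ is the fundamental group of the exterior $E$ of a knot $\bS^{n-3}\subset\bS^{n-1}$. Let $\mu$ be a meridian. Put $R_1=E\times[0,1]$ and $N_1=\partial R_1$. We identify $E$ with $E\times\{0\}\subset N_1$; this splits the map $\pi_1(N_1)\to G$.

The group $\Wh(SL_2(\mathbb F_5))$ has positive rank, and its involution is trivial modulo torsion \cite[\S6]{Mi}. It is a retract of $\Wh(G)$, so there is $\tau\in\Wh(G)$ with $\tau+\bar\tau\neq0$. Choose an $h$-cobordism on $N_1$ whose torsion maps to $\tau$, and let $R'$ be the union of $R_1$ with the double of this $h$-cobordism. The boundary of $R'$ is a second copy of $N_1$.

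Folding the double and retracting gives a homotopy equivalence $R'\to R_1$ that is the identity on $R_1$ and identifies the two copies of $N_1$. In particular, the two inclusions of $E$ in $R'$ are homotopic. By the duality formula for $h$-cobordisms \cite[\S10]{Mi}, and because $n$ is odd, the inclusion $E\subset\partial R'\subset R'$ is a homotopy equivalence with torsion $\tau+\bar\tau$.

Let $Z=\bS^1\times\bD^{n-1}$ be a tubular neighborhood of $\mu$ in the interior of $R'$. Embed $Z$ also in $\bD^n$ in the standard way. Put
\[
R_2=R'\setminus\Int Z,\qquad R_3=\bD^n\setminus\Int Z,\qquad R_4=\bD^n .
\]
The manifold $R_1\cup_{N_1}R'$ is homotopy equivalent to the double of $R_1$, which has fundamental group $G$ and the homology of $\bS^1\times\bS^{n-1}$. The union of the $R_j$ is obtained from it by surgery on $\mu$, so it is a homotopy sphere. The pieces are connected, so we can choose $f$ with only two local extrema. The germ is then of type $(1,1)$, and it has property $\PH$ by Lemma \ref{blocks}(i).

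Suppose that it extends, and let $V$ be given by Lemma \ref{blocks}(ii). Since $V\cup R_3\cup R_4$ is a sphere, $V$ is a knot exterior, and $H^1(V)\to H^1(N_2)$ is bijective. So the identity of $N_2$ extends to a map $V\to Z$. Together with the identity of $R_2$, it defines a map $u:R_2\cup V\to R'$.

The inclusion $E\subset R_2\cup V\cong R_1$ is a simple homotopy equivalence. Hence $u$ is a homotopy equivalence with torsion $\tau+\bar\tau$. On the other hand, $u$ is the identity on $R_2$, so its torsion is that of the chain equivalence
\[
C_*(V,N_2;\Z G)\longrightarrow C_*(Z,N_2;\Z G).
\]
This map is induced from a map of finite based free complexes over $\Z[\mu^{\pm1}]$. Since $\Z G$ is free over $\Z[\mu^{\pm1}]$, that map is already a chain equivalence. So the torsion of $u$ comes from $\Wh(\Z)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp} for $n$ even]
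Let $E$ be the mapping torus of a self-map of $\bS^1\cup_7e^2$ that multiplies $\pi_1=\Z/7$ by $2$. It is a $3$-dimensional complex with fundamental group $G=\Z/7\rtimes\Z$, and the projection $E\to\bS^1$ is a homology equivalence. By general position, embed a polyhedral model of $E$ in $R_1=\bS^1\times\bD^{n-1}\subset\bD^n$, in the homotopy class of this projection. Let $Z$ be a smooth regular neighborhood, and put
\[
N=\partial Z,\qquad R_2^0=R_1\setminus\Int Z,\qquad R_3^0=\bD^n\setminus\Int Z,\qquad R_4=\bD^n .
\]
The fundamental groups of $N$, $R_2^0$ and $R_3^0$ are $G$, $\Z$ and $1$. The chain $R_1\cup R_2^0\cup R_3^0\cup R_4$ is simply connected. It is obtained from $\Sn$ by cutting along $N_1=\partial R_1$ and gluing in the double of the homology cobordism $R_2^0$. So it is a homotopy sphere.

We now modify it along $N$. Let $\chi$ be a non-trivial character of $\Z/7$. For a form $\lambda$ over $\Z[\Z/7]$, write $\sign_\chi\lambda$ for its $\chi$-signature; skew-hermitian forms are first multiplied by $\sqrt{-1}$. The multisignatures of the elements of $L_n^s(\Z[\Z/7])$ form a subgroup of finite index among the real virtual characters if $n\equiv0\pmod4$, and among the purely imaginary ones if $n\equiv2\pmod4$ \cite[Theorem 13A.4]{Wa}. No two of $\chi,\chi^2,\chi^4$ are complex conjugate. So there is $\lambda\in L_n^s(\Z[\Z/7])$ that maps to $0$ in $L_n^s(\mathrm{pt})$ and satisfies
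\[
c:=\sign_\chi\lambda+\sign_{\chi^2}\lambda+\sign_{\chi^4}\lambda\neq0 .
\]

Let $\ell$ be a large integer. By Wall's realization theorem, the image of $\ell\lambda$ in $L_n^s(N)$ is the obstruction of a normal cobordism $\Omega$ from the identity of $N$ to a simple homotopy equivalence $g:N_2\to N$. This obstruction dies in $L_n^s(R_2^0)$ and in $L^s_n(R_3^0)$, since $\Z/7$ dies in their fundamental groups. Surgery on $R_2^0\cup\Omega$ and on $\Omega\cup R_3^0$ therefore gives homotopy equivalences $R_2\to R_2^0$ and $R_3\to R_3^0$. They restrict to $g$ on $N_2$ and to the identity on the other boundary components.

The chain $R_1\cup R_2\cup R_3\cup R_4$ is again a homotopy sphere. The pair $(R_2,N_2)$ is $1$-connected, so by Theorem \ref{trade} we can choose the germ of type $(1,2)$. It has property $\PH$ by Lemma \ref{blocks}(i), applied to the union of $Z$ with the mapping cylinder of $g$.

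Suppose that the germ extends, and write $R_1=R_2\cup V$ as in Lemma \ref{blocks}(ii). The inclusion $R_2\subset R_1$ is bijective on $\pi_1$, as both groups are identified with $\pi_1(N_1)=\Z$. Denote by a hat the triple covers defined by $\Z\to\Z/3$. We have $\pi_1(\hat N_2)=\Z/7\times3\Z$, and we extend $\chi$ to this group by projection. Since $\hat R_1\simeq\bS^1$, the Mayer--Vietoris sequence shows that $H_1(\hat N_2)\to H_1(\hat V)$ is bijective. So $\chi$ extends over $\hat V$, with values in the seventh roots of unity. The same sequence gives
\[
\dim H_k(\hat V;\mathbb F_7)\leq\dim H_k(\hat N_2;\mathbb F_7)=\dim H_k(\hat N;\mathbb F_7).
\]
The left side bounds the $k$-th Betti number of $\hat V$. It also bounds the $\chi$-twisted Betti number: reduce the twisted chain complex over $\Z[\zeta]$, where $\zeta=e^{2\pi i/7}$, modulo the prime $1-\zeta$. Hence the defect $\sign_\chi-\sign$ of $\hat V$ is bounded independently of $\ell$.

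The defect of the closed oriented manifold $\hat Z\cup\hat\Omega\cup\hat V$ is zero, because it is a bordism invariant and the reduced oriented bordism groups of $B\Z/7$ are finite. By Novikov additivity, the defect of $\hat\Omega$ is bounded independently of $\ell$.

However, modulo classes coming from the boundary, the intersection form of $\Omega$ over $\Z G$ is induced from $\ell\lambda$. Its restriction to $\Z/7\times3\Z$ is induced from the sum of the three conjugates of $\ell\lambda$ under multiplication by $1$, $2$ and $4$. So the defect of $\hat\Omega$ is $\pm\ell c$. This is a contradiction for large $\ell$.
\end{proof}

\section{The stable range}\label{stablesec}

\begin{theorem}\label{stable}
Let $n\geq5$ and let $\tf$ be of type $(a,b)$ with $a,b\geq2$. Then $\tf$ extends non-critically in each of the following cases:
\begin{itemize}
\item[(i)] $a+2b>n$ and $\tf$ has property $\Pu$;
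\item[(ii)] $a+b+\min(a,b)>n$ and $\tf$ has property $\Pst$;
\item[(iii)] $a+b\geq n-1$ and $\tf$ has property $\PP$.
\end{itemize}
\end{theorem}

We first compare the three kinds of reductions.

\begin{lemma}\label{lift}
Let $\tf$ be of type $(a,b)$ with $a\geq2$. If $2a+b>n$, every reduction in spectra comes, up to equivalence, from a reduction in spaces. If $a+b\geq n-1$, every reduction in chain complexes comes, up to equivalence, from a reduction in spectra.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the suspension spectrum functor in the first case, and the chain complex functor in the second. Let $\Gamma$ be its right adjoint. For an $(a-1)$-connected object $Z$, the unit $Z\to\Gamma\Lambda Z$ is $(2a-1)$-connected in the first case, by Freudenthal's theorem. It is $(a+1)$-connected in the second case, by Hurewicz's theorem. Under our hypotheses, it is $(n-b)$-connected in both cases.

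Let $\Lambda X\to\mathbf K$ be the given reduction. We construct inductively compatible factorizations $X_i\to K_i\to\Gamma\mathbf K_i$ of its adjoint, such that $\Lambda K_i\to\mathbf K_i$ is an equivalence. Take $K_1$ to be a point. If $x_i$ has label $-$, let $K_i$ be the homotopy pushout of $K_{i-1}\leftarrow X_{i-1}\to X_i$; this works because $\Lambda$ preserves pushouts.

If $x_i$ has label $+$ and $i<m$, put $K_i=K_{i-1}$. We must lift $X_i\to\Gamma\mathbf K_i\simeq\Gamma\Lambda K_{i-1}$ to $K_{i-1}$, relative to $X_{i-1}$. This is possible, since $K_{i-1}$ is $(a-1)$-connected and the new cell has dimension at most $n-b$.

Finally, $K_{m-1}$ is acyclic and $1$-connected, hence contractible. We take $K_m$ to be a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By Lemmas \ref{chains} and \ref{lift}, case (iii) follows from case (ii), and case (ii) from case (i). So let $a+2b>n$, and let $r:X\to K$ be a reduction in spaces. We have $2(a+b)\geq n+1+a\geq2k+3$, hence
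\begin{equation}\label{ab}
a+b\geq k+2 .
\end{equation}

Apply Lemma \ref{duality} to the stabilization of $r$. Then apply Lemma \ref{lift} to the germ $-\tf$, which is of type $(b,a)$. We obtain a reduction $r':Y\to K'$ of $-\tf$ in spaces such that, stably, $(r\boxtimes r')_*\Delta=0$. Put
\[
E=\bigcup_{i=1}^mK_i\times K'_{i-1}\times[t_{i-1},t_i]\ \subset\ K_m\times K'_0\times\mathbb R .
\]
Let $B$ be the mapping cylinder of $(r,r',f):\Sn\to E$, after a cellular approximation that respects the pieces. It is sliced, with $C_i\simeq K_i\times K'_{i-1}$ and, for $0<i<m$, with $B_i\simeq K_i\times K'_i$. We check the hypotheses of Theorem \ref{realize}.

First, $B$ is a $(k+1)$-filling. For $i=1$ and $i=m$, the slice and its faces are contractible. Let $1<i<m$. We treat a point $x_i$ of label $-$, the other case being symmetric. Let $j\geq a$ be its index. Since $K'_i\simeq K'_{i-1}$, the inclusion $\partial_1C_i\subset C_i$ is an equivalence. By the K\"unneth formula,
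\[
H_*(C_i,B_{i-1})\cong H_{*-j}(K'_{i-1}).
\]
The homology $H_*(\partial_0C_i,B_{i-1})=H_*(T_i,L_{i-1})$ is a single copy of $\Z$ in degree $j$. It maps isomorphically onto $H_j(C_i,B_{i-1})$, as one sees by projecting to $K_i$. Therefore
\[
H_*(C_i,\partial_0C_i)\cong\tilde H_{*-j}(K'_{i-1}),
\]
which vanishes in degrees less than $a+b$. Both spaces are simply connected, so $\partial_0C_i\subset C_i$ is $(a+b-1)$-connected. By \eqref{ab}, it is $(k+1)$-connected.

Next, consider the subspace of $E$ obtained by replacing each $K_i\times K'_{i-1}$ by $K_i\vee K'_{i-1}$. It is equivalent to $K_m\vee K'_0$, hence contractible. The suspension spectrum of the quotient is $K\boxtimes K'$. So the stable class of $\Sn\to B$ is $(r\boxtimes r')_*\Delta=0$.

Finally, the projections of $E$ onto $K_m$ and $K'_0$ extend $r$ and $r'$. So hypothesis (ii) of Theorem \ref{realize} holds for both $\tf$ and $-\tf$. If $n$ is odd, that theorem applies to $\tf$. If $n$ is even, then $k\geq3$, and \eqref{ab} gives $\max(a,b)\geq3$; so it applies to $\tf$ or to $-\tf$.
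\end{proof}

The counterexample to the sufficiency of $\PP$ in \cite[Section 4.3]{Se} has type $(a,b)$ with $a+b=n-2$, just outside case (iii). It is built on the Hopf map. Replacing the Hopf map by a Whitehead product shows that the range in case (ii) is optimal.

\begin{proposition}\label{whitehead}
Let $a,b\geq2$ and $a+b+\min(a,b)\leq n$. There is a germ of type $(a,b)$ that has property $\Pst$ and does not extend non-critically.
\end{proposition}

\begin{proof}
By Lemma \ref{duality}, property $\Pst$ passes from a germ to its opposite. So we may assume that $2a+b\leq n$. Put
\[
P=\bigl((\bS^a\times\bS^a)\setminus\Int\bD^{2a}\bigr)\times\bD^{n-2a}.
\]
This is a boundary connected sum of two copies of $\bS^a\times\bD^{n-a}$. Starting from a ball, attach handles in the following order.
\begin{itemize}
\item A trivial handle $u$ of index $2a-1$ and label $+$.
\item Two trivial handles of index $a$ and label $-$. The result is the boundary connected sum of $\bS^{2a-1}\times\bD^{n-2a+1}$ and $P$.
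\item A handle $z$ of index $2a$ and label $+$. It is attached along the framed connected sum of a sphere that cancels $u$ and the attaching sphere, in $\partial P$, of the last handle of $\bS^a\times\bS^a\times\bD^{n-2a}$. This sum meets the belt sphere of $u$ transversally in one point, so the result is diffeomorphic to $P$.
\item Two handles of index $a+1$ and label $-$ that turn $P$ into a ball.
\item An $n$-handle that completes the standard sphere.
\end{itemize}
This defines a germ of type $(a,b)$.

Just below $z$, the sublevel set is equivalent to $\bS^{2a-1}\vee\bS^a\vee\bS^a$. In any reduction, $K$ is contractible just above $u$. So just below $z$ the map $r$ is the collapse onto $\bS^a\vee\bS^a$. It sends the attaching map of $z$, up to sign, to the Whitehead product of the two inclusions. This class is not zero. Hence $\Pu$ fails, and the germ does not extend, by Theorem \ref{necessary}.

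Stably, the Whitehead product vanishes, so $r$ extends over $z$ as a map of spectra. This extension is bijective on $H_a$. The two $(a+1)$-cells therefore kill the homology of $\bS^a\vee\bS^a$, and the resulting spectrum is contractible. So $\Pst$ holds.
\end{proof}

\end{document}
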